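# The Feder–Gitler conjecture and the Chern classes of rank two bundles on projective spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the degrees of the self-maps of $\mathbb HP^n$ for every $n$, proving the 1973 conjecture of Feder and Gitler. We also determine the Chern classes of the topological complex vector bundles of rank two on $\mathbb CP^n$ for every $n$: Schwarzenberger's integrality conditions are sufficient unless $n=5$. The two problems had been solved for $n\le5$ and $n\le6$ respectively.

## 1. Introduction

Which cohomology classes are the characteristic classes of a bundle with a given structure group? Čadek, Crabb and Vanžura [CCV] showed that on a spin$^c$ $8$-manifold the answer, for many groups, consists of primary conditions and the integrality of an index. In particular they found the second Chern classes of twisted quaternionic line bundles [CCV, Corollary 8.4]. They call the existence of such criteria surprising, and trace it to special features of dimension $8$.

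In higher dimensions the obstructions for the groups $Sp(1)$ and $U(2)$ lie in the homotopy groups of $S^3$. These are not known in general, and $K$-theory detects only a small part of them. The classical test cases are $\mathbb HP^n$ and $\mathbb CP^n$. We settle both in all dimensions.

**Theorem A.** *Let $n\ge1$ and $k\in\mathbb Z$. There is a self-map of $\mathbb HP^n$ inducing multiplication by $k$ on $H^4$ if and only if, for $1\le i\le n$,*
$$
\prod_{j=0}^{i-1}(k-j^2)\equiv0 \quad \begin{cases}\bmod\ (2i)!& (i\text{ even}),\\ \bmod\ (2i)!/2& (i\text{ odd}).\end{cases}\tag{$FG_i$}
$$

We call $k$ the *degree*. Equivalently, these conditions characterize the second Chern classes $ku$ of quaternionic line bundles on $\mathbb HP^n$, where $u$ is $c_2$ of the Hopf bundle.

**Theorem B.** *Let $n\ge2$ and $c_1,c_2\in\mathbb Z$, and let $\alpha,\alpha'$ be the roots of $t^2-c_1t+c_2$. If $n\ne5$, there is a topological complex vector bundle of rank two on $\mathbb CP^n$ with Chern classes $c_1,c_2$ if and only if*
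$$
\binom{\alpha}{i}+\binom{\alpha'}{i}\in\mathbb Z\qquad(1\le i\le n).\tag{$S_n$}
$$
*If $n=5$, such a bundle exists if and only if $(S_5)$ holds and $c_1^2-4c_2\not\equiv20\pmod{32}$.*

### Previous results

Feder and Gitler [FG] proved that their congruences are necessary and conjectured that they are sufficient. Sufficiency was known for $n=2$ (Arkowitz–Curjel [AC]), $n=3$ (McGibbon [Mc2]), $n=4,5$ (Granja [Gr]) and $n=\infty$ (Sullivan [Su], with [FG]). McGibbon [Mc1] proved a stable version. For general $n$, Granja realized $p$-locally all degrees divisible by $p^{f}$, with $f$ linear in $n$. The conjecture requires an exponent logarithmic in $n$.

The necessity of $(S_n)$ is due to Schwarzenberger [Sc]. Rank two bundles were classified for $n=3,4$ by Atiyah and Rees [AR], and for $n\le6$ by Switzer [Sw]. For ranks at or near the stable range, see [Th] and [HO].

What is new here is sufficiency for all $n\ge6$ in Theorem A and for all $n\ge7$ in Theorem B.

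### Method

Like Granja, we use the vanishing line of the unstable Adams spectral sequence of $S^3$ and, at one point, the $e$-invariant. We factor the Chern class map of $BU(2)$ through a minimal Adams tower $\{Y_s\}$.

The main new observation is Lemma 3.1. If a map $\mathbb CP^\infty\to Y_s$ is realized by a bundle on $\mathbb CP^{m-1}$, then its pullback along the $p$-th power map lifts $m$ stages further. The vanishing line then realizes the pullback on $\mathbb CP^{pm-1}$, apart from edge effects at $p=2$. Iterating this gives exactly the range allowed by $K$-theory.

This proves Theorem B and the odd-primary part of Theorem A. At the prime $2$ the space $\mathbb HP^\infty$ has no such power map, and Sections 5 and 6 construct a substitute.

### Conventions

Fix a prime $p$. Cohomology has coefficients $\mathbb F_p$ unless stated otherwise. Put
$$Y=BU(2)^\wedge_p,\qquad K=K(\mathbb Z_p,2)\times K(\mathbb Z_p,4),$$
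and let $Y\to K$ be given by $(c_1,c_2)$. By Sullivan's arithmetic square, two integral classes on a finite complex $X$ are the Chern classes of a rank two bundle provided that the corresponding map $X\to K$ lifts to $Y$ for every $p$. The bundle can be chosen to induce the given lifts.

Any map $A\to X$ is regarded as a pair $(X,A)$, using mapping cylinders. A map of pairs is a *ghost* if it induces zero on mod $p$ cohomology. We write $S(W)$ and $D(W)$ for the unit sphere and disc of a representation $W$, and $P_{h\Gamma}$ for the Borel construction on a $\Gamma$-space $P$.

## 2. A minimal tower

For $s\ge0$ and $d\ge6$ put
$$\Lambda^s_d=\operatorname{Ext}^{s+1}_{\mathcal U}(\Sigma^3\mathbb F_p,\Sigma^{d+s-1}\mathbb F_p),$$
where $\mathcal U$ is the category of unstable modules. This is the part of the unstable Adams $E_2$-term of $S^3$ that has filtration $s+1$ and contributes to $\pi_{d-2}S^3$. Put $\Lambda^s_d=0$ for $d\le5$.

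We use the following facts, due to Adams [Ad], Mahowald [Ma], Miller [Mi1] and Harper–Miller [HM]. They are collected in [Gr, Theorem 3.2 and its proof]. In Granja's charts, $\Lambda^s_d$ sits at position $(d-1,s)$.

**(F1)** For $p$ odd, $\Lambda^s_d=0$ if $d\le2(p-1)s+2p$.

**(F2)** For $p=2$ and $\ell\ge0$, $\Lambda^s_d=0$ if $s$ exceeds the following bound.

| $d-8\ell$ | 6 | 7 | 8 | 9 | 10 | 11 | 12 | 13 |
|---|---|---|---|---|---|---|---|---|
| bound | $4\ell$ | $4\ell+1$ | $4\ell+2$ | $4\ell+2$ | $4\ell+3$ | $4\ell$ | $4\ell$ | $4\ell+2$ |

**(F3)** For $p=2$, $\Lambda^{4\ell}_{8\ell+6}=\mathbb Z/2$. There is an element $\mu\in\pi_{8\ell+4}S^3$ of filtration $4\ell+1$ with nonzero image in $\pi_{8\ell+1}KO$. In particular $\mu\eta$ is not divisible by $2$.

**(F4)** For $p=2$, $\Lambda^{4\ell+1}_{8\ell+8}=\Lambda^{4\ell+2}_{8\ell+8}=\mathbb Z/2$. There is an element of $\pi_{8\ell+6}S^3$ of filtration $4\ell+2$ whose stable real $e$-invariant has order $4$.

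**Proposition 2.1.** *There is a tower $Y\to\cdots\to Y_1\to Y_0=K$ of simply connected spaces, with $Y\simeq\operatorname{holim}Y_s$, having the following properties.*

1. *$Y_{s+1}$ is the homotopy fibre of a map $\kappa_s:(Y_s,Y)\to\big(\prod_dK(\Lambda^s_d,d),*\big)$.*
2. *The order of $\pi_d(Y_s,Y)$ is at most $\prod_{\sigma\ge s}|\Lambda^\sigma_d|$.*
3. *For $d\ge6$, the image of $\pi_d(Y_s,Y)\to\pi_{d-1}Y=\pi_{d-2}S^3\otimes\mathbb Z_p$ contains all elements of Adams filtration at least $s+1$.*

*Proof.* **Step 1: a non-minimal tower.** Work with pointed simplicial sets, with $Y\subset K$. Let $\{R_sX\}$ be the Bousfield–Kan tower for $R=\mathbb F_p$, with $R_{-1}X=*$. We use these standard properties [BK1, Chapters I–II], [BK2].

- The map $R_sX\to R_{s-1}X$ is naturally a principal fibration, whose group $G_sX$ is a simplicial $\mathbb F_p$-module.
- The groups $\pi_dG_sX\subset\pi_{d+s}R^{s+1}X$ form the $E_1$-term of the unstable Adams spectral sequence of $X$.
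- The functors $R_s$ preserve the connectivity of spaces and of maps.
- For $X=Y$ and $X=K$ we have $X\simeq\operatorname{holim}R_sX$.

Let $T_s$ be the homotopy pullback of $R_{s-1}Y\to R_{s-1}K\leftarrow K$. Then $T_0=K$, each $T_s$ is simply connected, and $\operatorname{holim}T_s\simeq Y$.

Let $Z$ be the restriction of the bundle $R_sK\to R_{s-1}K$ to $R_{s-1}Y$. It is induced from the bundle $R_sY$ along $G_sY\subset G_sK$. So it fibres over $C_s=G_sK/G_sY$, with fibre $R_sY$. Since $T_s\simeq Z\times^h_{R_sK}K$, the space $T_{s+1}$ is the homotopy fibre of a map $(T_s,Y)\to(C_s,*)$.

The map $H_*Y\to H_*K$ is injective. Hence $RY\to RK$ has a homotopy retraction, and so does $R^{s+1}Y\to R^{s+1}K$. Therefore $E_1(Y)\to E_1(K)$ is injective. The quotient complex is $\pi_*C_\bullet$, with differential $d_1$ induced by $\Omega C_s\to T_{s+1}\to C_{s+1}$.

If $H^*X$ is a polynomial algebra of finite type on even generators, then
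$$E_2^{s,t}(X)=\operatorname{Ext}^s_{\mathcal U}(\Sigma^{-1}QH^*X,\Sigma^{t-1}\mathbb F_p);$$
see [Bo] and [Mi2, §2]. For $Y$ we have $\Sigma^{-1}QH^*Y=\Sigma\mathbb F_p\oplus\Sigma^3\mathbb F_p$. So $E_2(Y)$ is the shifted sum of the $E_2$-terms of $S^1$ and $S^3$.

In degrees $t-s\le4$ it consists of the towers detecting $\pi_2Y$ and $\pi_4Y$. These map isomorphically onto $E_2(K)$, which has nothing in other degrees. The long exact sequence now shows that the cohomology of $(\pi_*C_\bullet,d_1)$ at $\pi_dC_s$ is $\Lambda^s_d$.

**Step 2: cancelling $d_1$.** Suppose that the tower has been modified through stage $s$, which we now call $Y_s$, so that $d_1$ vanishes on $\pi_*C_\sigma$ for $\sigma<s$. The spaces $C_\sigma$ are products of Eilenberg–Mac Lane spaces of $\mathbb F_p$-vector spaces. Choose splittings
$$C_s\simeq C'\times C'',\quad C_{s+1}\simeq J\times J',\qquad \pi_*C'=\ker d_1,\quad\pi_*J=\operatorname{im}d_1 .$$

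Let $Y_{s+1}$ be the fibre of $Y_s\to C'$. The fibre $\Omega C''$ of $T_{s+1}\to Y_{s+1}$ maps to $J$ by an equivalence. So $T_{s+1}\to Y_{s+1}\times J$ is an equivalence under $Y$, and $Y_{s+1}$ is identified with the fibre of $T_{s+1}\to J$. It follows that $T_{s+2}$ is the fibre of a map $(Y_{s+1},Y)\to(J',*)$.

Replace $T_{s+1},C_s,C_{s+1}$ by $Y_{s+1},C',J'$. This removes an acyclic summand from the complex and makes $d_1$ vanish on $\pi_*C'$. Induction on $s$ gives a tower satisfying (1). It is interleaved with $\{T_s\}$, so it has the same homotopy limit.

**Step 3: properties (2) and (3).** The groups $\pi_d(Y_s,Y)$ are finite and have inverse limit zero. So $\pi_d(Y_\sigma,Y)\to\pi_d(Y_s,Y)$ is zero for $\sigma\gg s$. The exact sequences $\pi_d(Y_{\sigma+1},Y)\to\pi_d(Y_\sigma,Y)\to\Lambda^\sigma_d$ give (2).

For (3), let $\mathcal D_sX$ be the fibre of $X\to R_{s-1}X$, so that $\pi_d(T_s,Y)\cong\pi_d(\mathcal D_sK,\mathcal D_sY)$. The term $E_2(K)$ vanishes in degree $d-1$, and the finite groups $\pi_{d-1}\mathcal D_sK$ have inverse limit zero. The derived exact couple therefore shows that $\pi_{d-1}\mathcal D_{s+1}K\to\pi_{d-1}\mathcal D_sK$ is zero.

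Suspension does not lower filtration, so an element of filtration at least $s+1$ lifts to $\pi_{d-1}\mathcal D_{s+1}Y$. Its image in $\pi_{d-1}\mathcal D_sY$ dies in $\pi_{d-1}\mathcal D_sK$. Hence the element comes from $\pi_d(T_s,Y)$, and so from $\pi_d(Y_s,Y)$. ∎

We arrange that all maps in the tower are fibrations. A map $f:(X,A)\to(Y_s,Y)$ is then a map $X\to Y_s$ together with a lift to $Y$ over $A$. It lifts to $(Y_{s+1},Y)$, unchanged on $A$, exactly when $f^*\kappa_s=0$. In particular:

> **Ghost principle.** If $f:(X,A)\to(Y_s,Y)$ is any map and $g:(X',A')\to(X,A)$ is a ghost, then $fg$ lifts to $(Y_{s+1},Y)$.

The spaces $Y_s$ are local with respect to mod $p$ homology.

**Lemma 2.2.**

1. *For $p$ odd, $(Y_s,Y)$ is $(2(p-1)s+2p)$-connected.*
2. *For $p=2$, $(Y_s,Y)$ is $(2s+3)$-connected. It is $(2s+4)$-connected if $s\equiv1\pmod 4$.*
3. *For $p=2$ and $s\equiv0\pmod 4$, $(Y_s,Y)$ is $(2s+5)$-connected and $\pi_{2s+6}(Y_s,Y)=\mathbb Z/2$. The fundamental class $\theta\in H^{2s+6}(Y_s,Y)$ satisfies $Sq^2\theta\in\{0,c_1\theta\}$.*

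*Proof.* The connectivity statements follow from (F1), (F2) and Proposition 2.1(2).

In case (3), let $F$ be the fibre of $Y\to Y_s$. By (F3) and Proposition 2.1, its first homotopy group is $\pi_{2s+5}F=\mathbb Z/2$, generated by a lift $\tilde\mu$ of $\mu$. Since $\tilde\mu\eta$ is not divisible by $2$, some homomorphism $\pi_{2s+6}F\to\mathbb Z/2$ is nonzero on it. This homomorphism carries the first $k$-invariant of $F$ to $Sq^2$. Hence $Sq^2$ kills the fundamental class of $F$. By the relative Serre spectral sequence, $Sq^2\theta\in H^2(Y_s)\cdot\theta$. ∎

## 3. Pulling back along the power map

In this section $\Gamma=SO(2)$, or else $p$ is odd and $\Gamma=O(2)$. Let $L=\mathbb C$ be the standard representation. Let $\psi:\Gamma\to\Gamma$ be the homomorphism that raises rotations to the $p$-th power and, in $O(2)$, fixes complex conjugation. We also write $\psi$ for the induced self-map of $B\Gamma$.

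The space $S(mL)_{h\Gamma}$ is either $\mathbb CP^{m-1}$ or doubly covered by it. In both cases its cohomology with coefficients in a finite $p$-group vanishes above degree $2m-2$. Let $x$ generate $H^2(BSO(2);\mathbb Z)$.

**Lemma 3.1.** *If $f:B\Gamma\to Y_s$ lifts to $Y$ over $S(mL)_{h\Gamma}$, then $f\psi$ lifts to $Y_{s+m}$.*

*Proof.* Put $P_i=(B\Gamma,S(i\psi^*L)_{h\Gamma})$. The map $f\psi$ is the composite
$$(B\Gamma,\emptyset)=P_0\to P_1\to\cdots\to P_m\xrightarrow{\ \psi\ }(B\Gamma,S(mL)_{h\Gamma})\xrightarrow{\ f\ }(Y_s,Y).$$
For $\Gamma=SO(2)$, the Thom isomorphism identifies $H^*P_{i+1}\to H^*P_i$ with multiplication by the Euler class $e(\psi^*L)=px=0$. For $\Gamma=O(2)$ and $p$ odd, these groups inject into those for $SO(2)$ by the transfer. So each $P_i\to P_{i+1}$ is a ghost. Apply the ghost principle $m$ times. ∎

**Proposition 3.2.** *Let $c:B\Gamma\to K$ be any map, and let $j\ge0$. Put $N=(p+1)p^j$. If both components of $c$ vanish mod $p$, we may instead put $N=2p^{j+1}$.*

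1. *For $p$ odd, $c\psi^j$ lifts to a stage $Y_s$ for which $(Y_s,Y)$ is $(2N-2)$-connected.*
2. *For $\Gamma=SO(2)$ and any $p$, the map $c\psi^j$ lifts to $Y$ over $\mathbb CP^{N-1}$, unless $p=2$ and $N=6$. In that case it lifts over $\mathbb CP^4$.*

*Proof.* If the components of $c$ vanish mod $p$, then $c$ is zero on reduced mod $p$ cohomology, so it lifts to $Y_1$. We start at stage $0$ for the first choice of $N$ and at stage $1$ for the second.

Let $p$ be odd and put $m(s)=(p-1)s+p+1$. The pair $(Y_s,Y)$ is $(2m(s)-2)$-connected. So Lemma 3.1 applies to every map $B\Gamma\to Y_s$, with $m=m(s)$. Both assertions follow from
$$m(0)=p+1,\qquad m(1)=2p,\qquad m(s+m(s))=p\,m(s).$$

Let $p=2$ and $N=2^{j+2}$. We claim that $c\psi^j$ lifts to $Y_{N-3}$, which is true for $j=0$. By Lemma 2.2(2), a map to $Y_{N-3}$ lifts to $Y$ over $\mathbb CP^{N-1}$. Lemma 3.1 then lifts its composite with $\psi$ to $Y_{2N-3}$, completing the induction.

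Let $p=2$ and $N=3\cdot2^j$. The map $c$ lifts to $Y$ over $\mathbb CP^2$. So $c\psi$ lifts to $Y_3$, and from there to $Y$ over $\mathbb CP^4$. So $c\psi^2$ lifts to $Y_8$.

Now suppose that $j\ge2$ and that $f:\mathbb CP^\infty\to Y_{N-4}$ lifts $c\psi^j$. The only obstruction to lifting $f$ to $Y$ over $\mathbb CP^{N-1}$ is $f^*\theta=\epsilon x^{N-1}$, with $\epsilon\in\mathbb F_2$. Since $f^*c_1$ is even, Lemma 2.2(3) gives
$$0=Sq^2(\epsilon x^{N-1})=\epsilon x^N\in H^*(\mathbb CP^\infty).$$
So $\epsilon=0$ and the lift exists. By Lemma 3.1, $f\psi$ lifts to $Y_{2N-4}$, completing the induction. ∎

## 4. Theorem B, and Theorem A at odd primes

### Proof of Theorem B

Assume $(S_n)$ and fix $p$. If $\alpha,\alpha'\in\mathbb Z_p$, the required lift is the sum of two $p$-adic line bundles, $\mathbb CP^n\to K(\mathbb Z_p^2,2)\to Y$.

Otherwise let $\mathcal O$ be the ring of integers of the quadratic field $\mathbb Q_p(\alpha)$. Call $\omega\in\mathcal O$ *good* if $\mathcal O=\mathbb Z_p[\omega]$ and, in the ramified case, $\omega$ is a uniformizer. Write
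$$\alpha=a+p^j\omega,\qquad a\in\mathbb Z_p,\quad j\ge0,\quad\omega\text{ good}.$$
Put $N=(p+1)p^j$ in the unramified case and $N=2p^{j+1}$ in the ramified case.

**Lemma 4.1.** *We have $n<N$.*

*Proof.* Call $P\in\mathbb Q_p[t]$ *numerical* if $P(\mathbb Z_p)\subset\mathbb Z_p$. The binomial polynomials form a $\mathbb Z_p$-basis of the numerical polynomials. So $(S_n)$ gives $\operatorname{Tr}P(\alpha)\in\mathbb Z_p$ for every numerical $P$ of degree at most $n$. We find a numerical $P$ of degree at most $N$ for which this fails.

The polynomial $\delta(t)=(t^p-t)/p$ is numerical. For $j\ge1$,
$$\delta(p^j\omega)=p^{j-1}\big(p^{j(p-1)}\omega^p-\omega\big),$$
and the expression in parentheses is good. So some numerical polynomial of degree $p^j$ sends $\alpha$ to a good element. By composing polynomials, it suffices to treat $\alpha=\omega$. Put $y=\delta(\omega)$.

In the unramified case $\omega^p-\omega$ is a unit, so $y\notin\mathcal O$. The trace form on $\mathcal O$ is unimodular. Hence $\operatorname{Tr}y$ or $\operatorname{Tr}(\omega y)$ is not integral. The corresponding polynomials have degree at most $p+1$.

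In the ramified case the norm of $y$ has valuation $-1$. This norm equals $\binom{\operatorname{Tr}y}{2}-\operatorname{Tr}\binom y2$. Hence $\operatorname{Tr}y$ or $\operatorname{Tr}\binom y2$ is not integral. The corresponding polynomials have degree at most $2p$. ∎

Let $\omega'$ be the conjugate of $\omega$. Apply Proposition 3.2(2) to $c=((\omega+\omega')x,\ \omega\omega'x^2)$, which vanishes mod $p$ in the ramified case. Unless $(p,N,n)=(2,6,5)$, we obtain a map $\mathbb CP^n\to Y$ with Chern roots $p^j\omega$ and $p^j\omega'$. Tensoring with the $p$-adic line bundle of class $ax$ gives Chern roots $\alpha$ and $\alpha'$.

The case $p=2$, $N=6$ is the unramified case with $j=1$. It occurs exactly when $c_1^2-4c_2\equiv20\pmod{32}$. This proves all the existence assertions.

It remains to exclude that congruence on $\mathbb CP^5$. This case lies within the range of [Sw], but we include a proof. After tensoring with a line bundle, we would have a quaternionic line bundle $\xi$ with $c_2=-kx^2$ and $k\equiv5\pmod8$.

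Let $z_i=[L^i\oplus L^{-i}]-[\mathbb H]\in\widetilde{KSp}(\mathbb CP^5)$. With $y=L+L^{-1}-2$, the classes $z_1$ and $z_2$ complexify to $y$ and $4y+y^2$. They generate $\widetilde{KSp}(\mathbb CP^5)$. Indeed, the Atiyah–Hirzebruch contributions are $\mathbb Z,\mathbb Z/2,\mathbb Z$ in degrees $4,6,8$, and the generator of the last complexifies to $2y^2$.

Write $\xi-\mathbb H=Az_1+Bz_2$. The Chern character gives $A+4B=k$ and $B=k(k-1)/12$, so $A$ and $B$ are odd. The second $KO$-valued symplectic Pontryagin class [CF] of $\xi$ is
$$\tbinom A2z_1^2+AB\,z_1z_2+\tbinom B2z_2^2 .$$
By [Fu], $KO(\mathbb CP^5)=\mathbb Z[y]/(2y^3,y^4)$, where $y$ now denotes the realification of $L-1$. Computing in $KO(\mathbb CP^\infty)\subset K(\mathbb CP^\infty)$ gives $z_1^2=y^2$, $z_1z_2=4y^2+y^3$ and $z_2^2=(4y+y^2)^2$. So the coefficient of $y^3$ in this class is odd. But the class vanishes for a quaternionic line bundle, a contradiction. ∎

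### Theorem A: reduction, and the odd primes

Let $k$ satisfy $(FG_1),\dots,(FG_n)$. By [AC] and [Mc2] we may assume $n\ge4$. It suffices to find, for each $p$, a map $\mathbb HP^n\to Y$ with $c_2=ku$. The resulting bundle has $c_1=0$, so it is classified by a map to $BSU(2)=\mathbb HP^\infty$, which compresses into $\mathbb HP^n$.

We use [Gr, Propositions 2.1 and 2.2], the latter due to Sullivan and Rector [Re]. They say that either $k$ is the degree of a self-map of $\mathbb HP^\infty_{(p)}$, in which case we are done at $p$, or $k\neq0$ and one of the following holds.

- $p$ is odd, $v_p(k)=2j$, and $2n<(p+1)p^j$.
- $p$ is odd, $v_p(k)=2j+1$, and $2n<2p^{j+1}$.
- $p=2$ and $m^2/2$ divides $k$, where $m$ is the least power of $2$ greater than $n$.

Let $p$ be odd and write $k=p^{2j}k_0$. The maps $BO(2)\to BSO(3)\leftarrow BS^3$ are mod $p$ homology equivalences. The Pontryagin class $p_1$ restricts to $x^2$ on $BSO(2)$ and pulls back to $-4u$ on $BS^3$.

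Apply Proposition 3.2(1) with $\Gamma=O(2)$ and $c=(0,-k_0p_1/4)$. Since $Y_s$ is local, we obtain a map $BS^3\to Y_s$ with $c_2=ku$. Here $(Y_s,Y)$ is $(2N-2)$-connected and $2n<N$. So the map lifts to $Y$ over $\mathbb HP^n$.

For the rest of the paper $p=2$.

## 5. The prime 2: a map on $BSO(3)$

Let $\Gamma=O(2)\subset SO(3)$, and let $V\subset\Gamma$ be the diagonal Klein four-group. Then $H^*BV=\mathbb F_2[a,b]$, and $H^*B\Gamma$ is the subring of symmetric polynomials. The real axis $L_{\mathbb R}\subset L$ is a representation of $V$ with $w_1=a$.

Let $\psi:\Gamma\to\Gamma$ square the rotations and fix conjugation. It maps $V$ into $V$. Say that a map from $B\Gamma$ or $BSO(3)$ to $Y_s$ has *weight* $r$ if $c_2$ restricts to $-rx^2$ on $BSO(2)$.

**Lemma 5.1.** *Let $m\ge4$ be a power of $2$, and let $r$ be divisible by $m^2/8$. There is a map $f:(B\Gamma,BV)\to(Y_{m-4},Y)$ of weight $r$, with $c_1=0$, that is constant on $BV$.*

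*Proof.* For $m=4$ take $(0,-rp_1):B\Gamma\to K$. It is null on $BV$, because $r$ is even and $H^4(BV;\mathbb Z_2)$ has exponent $2$. Given $f$ for $(m,r)$, we construct a map for $(2m,4r)$.

Let $A_i\to B\Gamma$ be the homotopy pushout of
$$BV\longleftarrow S(iL_{\mathbb R})_{hV}\longrightarrow S(iL)_{h\Gamma}.$$

*The map $f$ lifts to $Y$ over $A_m$, relative to $BV$.* The space $\Gamma\times_VS(mL_{\mathbb R})$ embeds in $S(mL)$ as the set of points with nontrivial stabilizer. So $(A_m,BV)$ has the cohomology of a relative complex of dimension $2m-2$. By Lemma 2.2(3), the only obstruction is the restriction of $f^*\theta\in H^{2m-2}(B\Gamma,BV)$.

Since $H^*B\Gamma\to H^*BV$ is injective, $f^*\theta$ is the coboundary of a polynomial $\varphi\in\mathbb F_2[a,b]$ of degree $2m-3$. After subtracting a symmetric polynomial we may write
$$\varphi=\epsilon\,a^{m-1}b^{m-2}+\epsilon'a^mb^{m-3}+(\text{a multiple of }a^{m+1}).$$
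We have $Sq^2f^*\theta=0$, so $Sq^2\varphi$ is symmetric. In $Sq^2\varphi$, the coefficient of $a^{m-1}b^m$ is $\epsilon\binom{m-2}2=\epsilon$. The coefficient of $a^mb^{m-1}$ is
$$\epsilon(m-1)(m-2)+\epsilon'\tbinom{m-3}2=0.$$
Hence $\epsilon=0$, and $a^m$ divides $\varphi$. Thus $\varphi$ vanishes on $S(mL_{\mathbb R})_{hV}$. So the obstruction vanishes in
$$H^*(A_m,BV)=H^*(S(mL)_{h\Gamma},S(mL_{\mathbb R})_{hV}).$$

*Pulling back gains $m$ stages.* Define $A_i'$ like $A_i$, using $\psi^*L$ and $\psi^*L_{\mathbb R}$. Then $f\psi$ factors as
$$(B\Gamma,BV)=(B\Gamma,A'_0)\to\cdots\to(B\Gamma,A'_m)\xrightarrow{\ \psi\ }(B\Gamma,A_m)\to(Y_{m-4},Y).$$

As a representation of $V$, $\psi^*L$ is the sum of the trivial line $\psi^*L_{\mathbb R}$ and a line with $w_1=a+b$. So there are cofibre sequences
$$\Sigma^i(BV_+)\to\operatorname{Th}(i\psi^*L\to B\Gamma)\to B\Gamma/A'_i .$$
Under the Thom isomorphisms, the first map induces restriction to $BV$ followed by multiplication by $(a+b)^i$. This is injective. So $H^*(B\Gamma,A_i')$ is a quotient of $\tilde H^{*-1}(\Sigma^i(BV_+))$, compatibly as $i$ varies.

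The inclusion $\Sigma^i(BV_+)\to\Sigma^{i+1}(BV_+)$ is null-homotopic. Hence each $(B\Gamma,A_i')\to(B\Gamma,A'_{i+1})$ is a ghost. By the ghost principle $f\psi$ lifts to $(Y_{2m-4},Y)$, and the lift is still constant on $BV$. ∎

**Lemma 5.2.** *A map $f:BO(2)\to Y_s$ that is null-homotopic on $BV$ extends, up to homotopy, over $BSO(3)$.*

*Proof.* Let $D_8$ and $S_4$ be the normalizers of $V$ in $O(2)$ and $SO(3)$. By Dwyer, Miller and Wilkerson [DMW], the homotopy pushout of $BO(2)\leftarrow BD_8\to BS_4$ maps to $BSO(3)$ by a mod $2$ homology equivalence. So it suffices to extend $f|BD_8$ over $BS_4$.

We have $S_4/V=S_3$ and $D_8/V=C_2$. Maps $BS_4\to Y_s$ that are null on $BV$ are the sections of a fibration over $BS_3$. Its fibre $M$ is the null component of $\operatorname{Map}(BV,Y_s)$. We are given a section over $BC_2$.

By induction up the tower, $\pi_1M$ has exponent a power of $2$, and $\pi_iM$ is a $\mathbb Z_{(2)}$-module for $i\ge2$. Consider the extension of fundamental groups
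$$1\to\pi_1M\to\Pi\to S_3\to1.$$
The given section determines an involution $t\in\Pi$. Choose a conjugate $t'$ with a different image in $S_3$. Then $tt'$ has order $3\cdot2^e$ for some $e$, and is inverted by $t$. So $t$ and $(tt')^{2^e}$ generate a copy of $S_3$ that splits the extension. The section therefore extends over the relative $2$-skeleton.

The remaining obstructions lie in $H^{i+1}(BS_3,BC_2;\pi_iM)$ for $i\ge2$. The Sylow subgroup $C_2$ is self-normalizing and meets its other conjugates trivially. By the double coset formula, restriction from $S_3$ to $C_2$ is an isomorphism in positive degrees for every $\mathbb Z_{(2)}[S_3]$-module. So these groups vanish. ∎

**Corollary 5.3.** *With $m$ and $r$ as in Lemma 5.1, there is a map $g:BSO(3)\to Y_{m-3}$ of weight $r$.*

*Proof.* The two lemmas give a map to $Y_{m-4}$ that is null on $BV$. Since $H^*BSO(3)\to H^*BV$ is injective, this map pulls $\kappa_{m-4}$ back to zero. ∎

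## 6. The prime 2: from $BSO(3)$ to $\mathbb HP^n$

Let $m\ge8$ be the least power of $2$ greater than $n$, and assume that $m^2/2$ divides $k$. Take $g$ from Corollary 5.3 with $r=k/4$. Its pullback to $BS^3$ has $c_2=ku$. We must lift this pullback about $m$ stages further over $\mathbb HP^{m-1}$.

Let $W$ be the three-dimensional representation of $SO(3)$, viewed also as a representation of $G=S^3$. For $1\le B\le\infty$ put
$$X_B=S(BW)_{hG},\qquad\bar X_B=S(BW)_{hSO(3)}.$$
Then $X_\infty\simeq BG$ and $\bar X_\infty\simeq BSO(3)$. We first construct lifts on the spaces $X_B$, and then assemble them.

### 6.1. Lifts on the spaces $X_B$

**Lemma 6.1.** *Let $F_{m-3}:X_\infty\to Y_{m-3}$ be the pullback of $g$. For $m-3<\sigma\le2m-3$ there are maps $F_\sigma$ to $Y_\sigma$, defined on the largest $X_B$ with*
$$2\sigma+3(B-1)\le4m-6,$$
*such that $F_\sigma$ lifts the restriction of $F_{\sigma-1}$.*

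*Proof.* The pair $(\bar X_{i+1},\bar X_i)$ is the Thom pair of a bundle of rank $3i$ over $\bar X_1\simeq\mathbb CP^\infty$. So we may take the $\bar X_B$ to be nested CW complexes, with one cell of dimension $3i+2j$ for each $0\le i<B$ and $j\ge0$. The Gysin sequence gives
$$M:=H^*\bar X_B=\mathbb F_2[w_2,w_3]/(w_3^B).$$
Counting cells shows that the mod $2$ cellular differential is zero. Hence $H^*(\bar X_B,\bar X_B^{(d-1)})$ is the ideal $M_{\ge d}$.

Let $q:X_B\to\bar X_B$ be the projection, a fibration with fibre $\mathbb RP^\infty$. Put $P(B,d)=(X_B,q^{-1}\bar X_B^{(d-1)})$. We claim that
$$P(B,d-2)\to P(B,d)\ \text{ is a ghost if }d>3(B-1).\tag{$*$}$$

The Serre spectral sequence of $P(B,d-2)$ has $E_2=M_{\ge d-2}\otimes\mathbb F_2[t]$, with $d_2t=w_2$. Multiplication by $w_2$ is injective on $M$, so
$$E_3=(M_{\ge d-2}/w_2M_{\ge d-2})\otimes\mathbb F_2[t^2].$$
If $d>3(B-1)$, every monomial in $M_{\ge d}$ is divisible by $w_2$. So $E_3$ vanishes in all columns $\ge d$. A class coming from $P(B,d)$ has Serre filtration at least $d$, and is therefore zero. This proves $(*)$.

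By Lemma 2.2(2), $g$ lifts to $Y$ on the $(2m-2)$-skeleton. This gives a map $P(\infty,2m-1)\to(Y_{m-3},Y)$. Inductively, suppose that we have a map $P(B,4m-7-2\sigma)\to(Y_\sigma,Y)$. Decrease $B$, if necessary, until $4m-7-2\sigma>3(B-1)$. This is the inequality of the lemma for $\sigma+1$. Now $(*)$ and the ghost principle give the next map. ∎

### 6.2. An Euler class

**Lemma 6.2.** *The stable cohomotopy Euler class of the bundle $4W$ over $\mathbb HP^6$ is zero.*

*Proof.* Let $Z_i$ be the spectrum of stable sections of the sphere bundle $S^{iW}$ over $\mathbb HP^6$. It has cells in dimensions $3i-4j$ for $0\le j\le6$. The Euler class $\gamma\in\pi_0Z_4$ is the composite
$$S^0\to Z_0\to Z_1\to Z_2\to Z_3\to Z_4.$$
The last four maps vanish in homology for degree reasons. So $\gamma$ has mod $2$ Adams filtration at least $4$.

Multiplication by $-1$ on one copy of $W$ gives a self-map $\tau$ of $Z_4$ that fixes $\gamma$ and acts by $-1$ on integral homology. Then $1-\tau$ is an equivalence after inverting $2$. Hence the order of $\gamma$ is a power of $2$.

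Let $Z_4\to Z'$ be restriction to $\mathbb HP^3$. The spectrum $Z'$ has cells in dimensions $0,4,8,12$. So $\pi_0Z'=\mathbb Z$, and $\gamma$ maps to zero.

The fibre of $Z_4\to Z'$ has cells in dimensions $-4,-8,-12$. The Adams $E_2$-term of the sphere vanishes in stems $4$, $8$ and $12$ in filtrations $\ge4$. So $E_2(Z_4)\to E_2(Z')$ is injective in stem $0$ in filtrations $\ge4$. Every nonzero class in stem $0$ of $E_2(Z')$ detects a nonzero element of $\pi_0Z'$. If $\gamma$ were nonzero, its image would therefore be nonzero. ∎

### 6.3. Assembling the lifts

For a $G$-space $P$, write $P[l]=(P\times S(\mathbb H^l))/G\subset P_{hG}$. This is a bundle over $\mathbb HP^{l-1}$. For $0\le j\le m/8$ put
$$l_j=m-7j,\qquad D_j=D(4jW)[l_j],\qquad\partial_j=S(4jW)[l_j].$$
Thus $(D_0,\partial_0)=(\mathbb HP^{m-1},\emptyset)$. The manifold $D_j$ has dimension $4m-4-16j$, and the relative cells of $(D_j,\partial_j)$ have dimensions divisible by $4$.

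For $j<m/8$ put $\lambda_j=2m-8-6j$, which is at least $m-3$. By Lemma 6.1, $F_{\lambda_j}$ is defined on $X_{4j+4}$, and $F_{\lambda_j+1}$ is defined on $X_{4j+1}$.

For $j\ge1$, call a map $h:\partial_j\to Y$ *admissible* if it lifts $F_{\lambda_{j-1}}|\partial_j$. For $j=0$ the empty map is admissible.

**Lemma 6.3.** *Let $0\le j<m/8$. Suppose that every admissible map $\partial_{j+1}\to Y$ extends over $D_{j+1}$. Then every admissible map $h:\partial_j\to Y$ extends to a map*
$$(D_j,\partial_j)\to(Y_{\lambda_j+1},Y).$$
*For $j=0$ this map may be chosen with $c_2=ku$.*

*Proof.* Write $l=l_j$ and $\lambda=\lambda_j$, and put
$$R=D(4(j+1)W)[l],\qquad U=S(4(j+1)W)[l],\qquad Q=U\cup D_{j+1}\subset R.$$
The space $U$ lies in $X_{4j+4}$ and contains $\partial_j$. Also $U\cap D_{j+1}=\partial_{j+1}$.

*A map on $Q$.* We have $\dim\partial_{j+1}=4m-21-16j\le2\lambda+3$. By Lemma 2.2(2), $h$ extends to a lift of $F_\lambda$ over $\partial_j\cup\partial_{j+1}$. On $\partial_{j+1}$ this lift is admissible, so it extends to a map $D_{j+1}\to Y$. Together with $F_\lambda|U$ this defines
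$$\Phi:(Q,\partial_j)\to(Y_\lambda,Y).$$

*Compressing $D_j$ into $Q$.* Write $\mathbb H^l=\mathbb H^{l-7}\oplus\mathbb H^7$. Let $\Sigma\cong\mathbb HP^6$ be the projective space of the second summand, inside the zero section of $R$. The complement $R\setminus\Sigma$ deformation retracts onto $Q$. To see this, expand the coordinates in $4(j+1)W\oplus\mathbb H^{l-7}$ until one of the two has norm $1$, shrinking the coordinate in $\mathbb H^7$ accordingly.

The submanifold $\Sigma$ lies in the interior of $D_j$. Let $\nu$ be its normal bundle there, of rank $\rho=12j+4l_{j+1}\ge4$. Its normal bundle in $R$ is $\nu\oplus4W$. To push $D_j$ off $\Sigma$ inside a tubular neighbourhood, it suffices to extend the inclusion $S(\nu)\to S(\nu\oplus4W)$ fibrewise over $D(\nu)$.

Such extensions are the sections of a bundle over $\Sigma$ with fibre $\Omega^\rho S^{\rho+11}$. Its stabilization has a section, by Lemma 6.2. The stabilization map is $(\rho+21)$-connected on fibres, and $\rho+21>24=\dim\Sigma$. So an extension exists. Hence the inclusion $D_j\subset R$ is homotopic, relative to $\partial_j$, to a map $\iota:D_j\to Q$.

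*Gaining one more stage.* We show that $\iota^*\Phi^*\kappa_\lambda=0$. The group $H^*(D_j,\partial_j)$ is concentrated in degrees divisible by $4$. So it suffices to show that $\Phi^*\kappa_\lambda$ vanishes in those degrees.

Put $U'=S((4j+1)W)[l]\subset U$, and consider
$$H^{4i}(R,\partial_j)\to H^{4i}(Q,\partial_j)\to H^{4i}(U',\partial_j).$$
The first map is onto. Indeed, $H^*(R,Q)$ is the reduced cohomology of the Thom space of $\nu\oplus4W$ over $\Sigma$, which is concentrated in degrees divisible by $4$.

Under the Thom isomorphisms for $4jW$, the composite is induced by the projection $S(W)[l]=\mathbb CP^{2l-1}\to\mathbb HP^{l-1}$. So the composite is injective, and therefore the second map is injective.

On $U'\subset X_{4j+1}$, the map $F_{\lambda+1}$ lifts $\Phi$. It is compatible with $h$ on $\partial_j$, because $h$ is admissible and $\lambda_{j-1}\ge\lambda+1$ when $j\ge1$. So $\Phi^*\kappa_\lambda$ vanishes on $(U',\partial_j)$. Hence $\Phi\iota$ lifts to $(Y_{\lambda+1},Y)$.

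Finally let $j=0$. The class $\Phi^*c_2$ lies in $H^4(Q;\mathbb Z_2)=H^4(R;\mathbb Z_2)$ and restricts to $ku$ on $U'$. So it equals $ku$. ∎

We record the case $4\mid d$ of (F2):
$$\Lambda^\sigma_d\ne0\ \Longrightarrow\ \begin{cases}\sigma\le d/2-2&\text{if }d\equiv0\pmod8,\\ \sigma\le d/2-6&\text{if }d\equiv4\pmod8.\end{cases}\tag{$**$}$$

**Proposition 6.4.** *There is a map $\mathbb HP^{m-1}\to Y_{2m-7}$ with $c_2=ku$.*

*Proof.* We show by downward induction on $j\ge1$ that every admissible map $\partial_j\to Y$ extends over $D_j$.

Let $j=m/8$. The map $F_{m-3}|\partial_j$ factors up to homotopy through the projection to $BG$, so it extends over $D_j$. We have $\dim D_j=2m-4$, and $(Y_{m-3},Y)$ is $(2m-2)$-connected. So the extension lifts to $Y$ relative to $\partial_j$.

Let $1\le j<m/8$. Lemma 6.3 gives a map $(D_j,\partial_j)\to(Y_{2m-7-6j},Y)$. The relative cells have dimensions $d\le4m-4-16j$ with $4\mid d$. For these $d$, $(**)$ shows that $\Lambda^\sigma_d\neq0$ implies
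$$\sigma\le2m-6-8j<2m-7-6j.$$
By Proposition 2.1(2), all obstructions to lifting to $Y$ vanish. This completes the induction.

Now apply Lemma 6.3 with $j=0$. ∎

### 6.4. End of the proof of Theorem A

Consider the obstructions to lifting the map of Proposition 6.4 to $Y$. They lie in the groups $\pi_{4i}(Y_{2m-7},Y)$ with $i\le m-1$. By $(**)$ these vanish unless $i=m-2$. So there is a lift $f:\mathbb HP^{m-3}\to Y$, and we are done if $n\le m-3$.

Suppose that $n\ge m-2$. Apply (F2), (F4) and Proposition 2.1 with $\ell=m/2-2$. The group $\pi_{4m-8}(Y_{2m-7},Y)$ has order at most $4$. Its image in $\pi_{4m-9}Y$ contains an element whose $e$-invariant has order $4$. So the $e$-invariant is injective on this group.

The image in $\pi_{4m-9}Y$ of our one remaining obstruction is the obstruction to extending $f$ over $\mathbb HP^{m-2}$. By the odd-primary case and the arithmetic square, $f$ comes from a self-map of $\mathbb HP^{m-3}$ of degree $k$.

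Granja [Gr, Proposition 4.2] proves the following. The obstruction to extending a self-map of $\mathbb HP^i$ over $\mathbb HP^{i+1}$ has zero stable $e$-invariant if and only if its degree satisfies $(FG_1),\dots,(FG_{i+1})$. Our $k$ satisfies these conditions for $i=m-3$.

So the remaining obstruction vanishes, and the lift to $Y$ exists over $\mathbb HP^{m-1}\supset\mathbb HP^n$. This completes the proof of Theorem A. ∎
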